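# Undecidability of the spectral gap for periodic elliptic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scalar, uniformly elliptic, periodic operators $-\rho^{-1}\nabla\cdot a\nabla$ on $\mathbb R^d$ are considered. Their coefficients are piecewise rational, so each operator is specified exactly by finitely many integers. The spectral bands can be computed with error bounds, and any gap can be certified in finite time. It is shown that nevertheless, in every sufficiently large fixed dimension, no algorithm decides whether there is a gap. This holds even for Laplace–Beltrami operators whose spectrum is known either to be $[0,\infty)$ or to have exactly one gap, inside a prescribed interval.

## 1. Introduction and Main Results

Ben-Artzi, Marletta and Rösler [3] showed that a single algorithm approximates the spectra of all sufficiently regular periodic Schrödinger operators. As they observe, the first thing one usually wants to know about a periodic medium is whether its spectrum has a gap. We prove that no algorithm answers this question for periodic media in general, even when it is given *exact formulas* for the coefficients.

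Let $\Omega_d$ be the class of selfadjoint operators
$$H=-\rho^{-1}\nabla\cdot a\nabla\quad\text{in }L^2(\mathbb R^d,\rho\,dx),$$
where the real symmetric matrix $a$ and the scalar $\rho$ are $\mathbb Z^d$-periodic, bounded, uniformly positive and piecewise rational (Definition 2.1). A *gap* is a component of $[0,\infty)\setminus\sigma(H)$.

**Theorem 1.1 (Gaps can be certified).** *Let $d\in\mathbb N$.*

1. *There is an algorithm that computes the endpoints of any given spectral band of any $H\in\Omega_d$ to any prescribed accuracy.*
2. *There is an algorithm that, given $H\in\Omega_d$, halts if and only if $\sigma(H)$ has a gap.*

**Theorem 1.2 (Gaps encode the word problem).** *Let $G$ be a group with $p$ generators and $q$ relators, and let $d\ge160(p+q+1)+49$. There is an algorithm that assigns to each word $w$ in the generators an operator $H_w\in\Omega_d$ such that*

1. *if $w\ne1$ in $G$, then $\sigma(H_w)=[0,\infty)$;*
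2. *if $w=1$ in $G$, then $\sigma(H_w)$ has exactly one gap, and this gap lies in $(5\pi^2,6\pi^2)$.*

*Moreover, $H_w$ is the Laplace–Beltrami operator of a periodic, piecewise rational metric on $\mathbb R^d$.*

**Theorem 1.3 (Gaps cannot be decided).** *Let $d\ge2929$.*

1. *No algorithm decides whether the spectrum of a given $H\in\Omega_d$ has a gap.*
2. *There is no computable $f:\mathbb N\to\mathbb N$ with the following property: whenever $H\in\Omega_d$ has a description of length $n$ and exactly one gap, that gap has length at least $1/f(n)$.*
3. *If ZFC is consistent, then for some $H\in\Omega_d$ the statement $\sigma(H)=[0,\infty)$ is true but unprovable in ZFC.*

Theorem 1.1 uses standard variational methods and is included for contrast. The main result is Theorem 1.2, and Theorem 1.3 is its consequence.

The restriction on the data is what makes the problem difficult. If coefficients were given by arbitrary programs, a halting problem could be hidden in a tiny bump. Here every first-order algebraic question about the coefficients is decidable by Tarski's theorem [20]. That theorem also decides the gap problem for Hermitian periodic banded matrices with rational entries, on lattices of any dimension. The obstruction therefore belongs to the continuum.

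The dimension has not been optimized. Our coefficients are discontinuous and anisotropic, and their contrast depends on $w$. The question remains open in dimensions $d\le3$ and for operators $-\Delta+V$.

### 1.1. The Solvability Complexity Index Hierarchy

The SCI hierarchy [2, 11] classifies problems by the number of limits needed to solve them. Problems in $\Delta_2$ need one limit, and problems in $\Delta_1$ need one limit with known error bounds. The lower bound in [3], and that for the gap problem for infinite matrices in [7], hide information where the algorithm has not yet looked. Structural information can remove such obstructions, as in [12].

Here the algorithm is a Turing machine and receives the entire operator. For $d\ge2929$ our results read as follows.

| Problem for $H\in\Omega_d$ | Class |
|---|---|
| computing a spectral band | $\Delta_1$ |
| deciding whether there is a gap | $\Delta_2\setminus\Delta_1$ |

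### 1.2. Periodic Operators

We refer to [15] for a survey. Figotin and Kuchment [9] constructed gaps for piecewise constant media, and Hoang, Plum and Wieners [14] gave a computer-assisted proof of a photonic band gap. Ammari, Gao and Qiu [1] recently constructed planar media with infinitely many gaps. By Theorems 1.1 and 1.3, computer-assisted proofs can find every gap in $\Omega_d$, but cannot always establish that there is none.

The closest earlier result is the undecidability of the spectral gap of translation-invariant quantum spin systems, due to Cubitt, Pérez-García and Wolf [8]. See [21] for a recent bulk version. Those constructions run a computation in a many-body state. We know of no earlier undecidability result for band gaps of a scalar periodic equation with finite algebraic data.

Several ingredients of our proof are borrowed.

- The passage from the word problem to matrix groups is due to Mihailova [17]. Breuillard and Kocharyan [6] combine it with a positivity argument.
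- The decomposition of a Laplacian over orbits of Fourier modes is familiar from torus bundles [4].
- Lemma 5.4 is a version of the equality case of the diamagnetic inequality, cf. [13].
- Dirichlet–Neumann bracketing is a standard way to open gaps, cf. [18].

A cube has no topology to carry the monodromy of a torus bundle. We replace monodromy by folding circles onto rotating slits. A fold realizes only a *reflection* of the lattice of modes, so we also prove an undecidability result for reflection groups, by a ping-pong argument.

### Organization of the paper

Section 2 contains definitions, and Section 3 proves Theorem 1.1. Section 4 encodes the word problem in a reflection group. Section 5 realizes that group by a medium in a cube. Theorems 1.2 and 1.3 are proved in Section 6.

## 2. Computing with Finite Data

**Definition 2.1 (Piecewise rational).** A map is *piecewise rational* if its domain is, up to a null set, a finite disjoint union of pieces with two properties. Each piece is defined by finitely many strict polynomial inequalities with integer coefficients. On each piece the map is given by rational functions with integer coefficients. These polynomials form its *description*.

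**Definition 2.2 (Medium).** A *medium* on a box is a piecewise rational pair $(a,\rho)$ with $M^{-1}\le a,\rho\le M$ for some $M$. Its operator is defined by the form $\int a\nabla u\cdot\overline{\nabla u}$ in $L^2(\rho\,dx)$.

We use two computable operations on media.

- A medium can be *transported* by a bi-Lipschitz map that is piecewise rational together with its inverse. This preserves spectra.
- The *product* of two media is $(\rho_2a_1\oplus\rho_1a_2,\ \rho_1\rho_2)$. Its operator is $H_1\otimes1+1\otimes H_2$, with spectrum $\sigma(H_1)+\sigma(H_2)$.

For $H\in\Omega_d$ let $H(k)$ be the operator in $L^2(\mathbb T^d,\rho\,dx)$, $\mathbb T=\mathbb R/\mathbb Z$, with form
$$h_k[u]=\int a(\nabla+\mathrm ik)u\cdot\overline{(\nabla+\mathrm ik)u}.$$
Denote its eigenvalues by $\lambda_1(k)\le\lambda_2(k)\le\cdots$. By Floquet–Bloch theory, $\sigma(H)$ is the union of the bands $\lambda_j([-4,4]^d)$.

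## 3. Computing the Bands

In this section we prove Theorem 1.1.

**Step 1: integrals.** Tarski's theorem lets us find an integer $M$ as in Definition 2.2. It also verifies bounds for a piecewise rational function on dyadic cubes. A bounded piecewise rational function is Riemann integrable, so a search finds upper and lower step functions whose integrals are arbitrarily close. Hence its Fourier coefficients are computable.

**Step 2: the resolvent.** Let $k\in[-4,4]^d$ be rational, let $T=(H(k)+1)^{-1}$, and let $f$ be a trigonometric polynomial with coefficients in $\mathbb Q(\mathrm i)$. Then
$$\langle Tf,f\rangle=\sup_u\big(2\operatorname{Re}\langle f,u\rangle-h_k[u]-\|u\|^2\big)=\inf_J\int\Big(a^{-1}J\cdot\bar J+\rho^{-1}|\rho f+(\nabla+\mathrm ik)\cdot J|^2\Big).$$
Indeed, integration by parts and Cauchy–Schwarz bound the first functional by the second. Equality holds for $u=Tf$ and $J=a(\nabla+\mathrm ik)u$. By Fourier truncation, both extrema may be taken over trigonometric polynomials with coefficients in $\mathbb Q(\mathrm i)$. Enumerating these computes $\langle Tf,f\rangle$ from both sides.

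**Step 3: eigenvalues.** Let $P_n$ be the orthogonal projection in $L^2(\rho\,dx)$ onto trigonometric polynomials of degree at most $n$. Then $\|(1-P_n)u\|^2\le M^2n^{-2}h_k[u]$, so $\|T-P_nTP_n\|\le2M/n$. By Steps 1 and 2 and polarization, the eigenvalues of $P_nTP_n$ are computable. Hence so is $\lambda_j(k)$.

By min–max, $\sqrt{\lambda_j}$ is $M$-Lipschitz in $k$, which proves (1). For (2), search for an index $j$ and an accuracy that certify $\max\lambda_j<\min\lambda_{j+1}$. ∎

## 4. Integer Reflection Groups

Fix $G=\langle x_1,\dots,x_p\mid y_1,\dots,y_q\rangle$ and put $r=40(p+q+1)+11$. Objects that depend only on $G$ and $d$ are chosen once and built into the algorithm.

We shall construct finite sets $E\subset\mathcal I$, elements $e_*\in E$ and $0\in\mathcal I\setminus E$, and vectors $\alpha_e\in\mathbb Z^{\mathcal I}$ for $e\in E$, with
$$|\mathcal I|=r,\qquad(\alpha_e)_e=2,\qquad(\alpha_e)_0=0.$$
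These define reflections and signs
$$s_e\xi=\xi-\xi_e\alpha_e,\qquad\chi_e(\xi)=\begin{cases}(-1)^{\xi_e}&e=e_*,\\1&e\ne e_*.\end{cases}$$
Note that $s_e^2=1$ and $\chi_e(s_e\xi)=\chi_e(\xi)$. Call an orbit $O$ of the group generated by the $s_e$ *balanced* if there is $\epsilon:O\to\{\pm1\}$ with
$$\epsilon(s_e\xi)=\chi_e(\xi)\,\epsilon(\xi)\qquad(\xi\in O,\ e\in E).\tag{4.1}$$

**Proposition 4.1.** *There are such data, and a computable map $w\mapsto\xi^w\in\mathbb Z^{\mathcal I}$ with $\xi^w_0=1$, such that the orbit $O_w$ of $\xi^w$ is balanced if and only if $w\ne1$ in $G$.*

### 4.1. A linear action

By Sanov's theorem [19], $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ generate a free group of rank two. We may therefore realize the free group $F$ on $x_0,x_1,\dots,x_p$ inside $SL_2(\mathbb Z)$, with every element congruent to $I$ modulo 2. Since $F$ is torsion free, $-I\notin F$.

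Let $\mathcal T$ be the family of $p+q+1$ automorphisms of the lattice $M_2(\mathbb Z)$ given by
$$X\mapsto x_jXx_j^{-1}\quad(0\le j\le p),\qquad X\mapsto y_jX\quad(1\le j\le q).$$
Write $h_0$ for conjugation by $x_0$. Let $\mathcal X_w\subset F$ be the orbit of $w$ under the group generated by $\mathcal T$.

**Lemma 4.2.** *If $w=1$ in $G$, then $I\in\mathcal X_w$. Otherwise there is $\epsilon_0:\mathcal X_w\to\{\pm1\}$ that changes sign under $h_0$ and is invariant under the other members of $\mathcal T$.*

*Proof.* The group generated by $\mathcal T$ contains left multiplication by every conjugate of every $y_j^{\pm1}$. This gives the first claim.

Now let $w\ne1$ in $G$. In the free product $G*\langle x_0\rangle$, each $X\in\mathcal X_w$ has the form $gwg^{-1}$. The centralizer of a nontrivial element of a free factor lies in that factor [16, Section 4.1]. Hence the exponent sum of $x_0$ in $g$ depends only on $X$. Let $\epsilon_0(X)$ be $-1$ raised to this sum. ∎

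### 4.2. Labellings

Let $\mathcal Q\cong\mathbb Z^{10}$ be the lattice of quadratic forms with integer coefficients in the entries of $X$. Put $\beta_1(X)=X_{11}^2+|X|^2$, where $|X|$ is the Frobenius norm. This form is primitive and positive definite, and its values on $F$ are odd.

Complete $\beta_1$ to a basis and add large multiples of $\beta_1$ to the other elements. This gives a basis $\beta_1,\dots,\beta_{10}$ of positive definite forms. Set $\beta_{k+10}=\beta_k$.

Form a graph with one cycle of 40 edges $(h,1),\dots,(h,40)$ for each $h\in\mathcal T$. The cycles begin and end at a common vertex $o$ and are otherwise disjoint. Let $E$ be the set of edges, and put $e_*=(h_0,1)$.

A *labelling* $\nu$ consists of a form $\nu_o\in\mathcal Q$ and integers $c_e(\nu)$, $e\in E$, such that for each $h$ the forms
$$\nu_{h,k}=\nu_o+\sum_{j=1}^kc_{(h,j)}(\nu)\beta_j\qquad(0\le k\le40)$$
satisfy $\nu_{h,40}=\nu_o\circ h$. Its form at the vertex $o$ is $\nu_o$. For $1\le k\le39$, its form at the vertex following the edge $(h,k)$ is $\nu_{h,k}$.

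Any ten consecutive $\beta_j$ form a basis. Thus any two forms can be joined along ten or more consecutive edges. In particular, for $1\le j\le10$ there is a labelling $\delta^j$ with $\delta^j_o=\beta_j$.

**Lemma 4.3.** *For each edge $e=(h,k)$ there are labellings $\nu^e$ and $\kappa^e$ such that*

1. *$\nu^e_{h,k-1}=-\beta_k$ and $c_e(\nu^e)=2$;*
2. *$\kappa^e_{h,k-1}=0$ and $c_e(\kappa^e)=0$;*
3. *$c_f(\kappa^e)\ne0$ for all $f\ne e$, and the form of $\kappa^e$ is positive definite at every vertex that is not an endpoint of $e$.*

*Proof.* We start with $\nu^e$. If $k\le20$, take $\nu^e_o=-\beta_k$ and zero coefficients before $e$ on its cycle. If $k>20$, take $\nu^e_o=\beta_k\circ h^{-1}$ and zero coefficients after $e$. Complete every cycle by the preceding observation.

For $\kappa^e$ we use the following fact. Suppose that each of $\beta,\beta'\in\mathcal Q$ is zero or positive definite. Then they can be joined along any twenty or more consecutive edges, with nonzero coefficients and positive definite intermediate forms.

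To see this, give all but the last ten edges the same large positive coefficient. The last ten coefficients are then determined, and they are negative. Each intermediate form is $\beta$ or $\beta'$ plus a nonempty positive combination of the $\beta_j$.

If $k\le20$, take $\kappa^e_o=\sum_{j<k}\beta_j$ and coefficient $-1$ before $e$. If $k>20$, take $\kappa^e_o=(\sum_{k<j\le40}\beta_j)\circ h^{-1}$ and coefficient $1$ after $e$. At least twenty edges of this cycle remain. Apply the fact to them and to each of the other cycles. ∎

### 4.3. Proof of Proposition 4.1

**Step 1: the reflections.** Let $\mathcal I=E\sqcup\{0,1,\dots,10\}$ and let $K$ be a large integer. Attach the labelling $\nu^e+K\kappa^e$ to the index $e\in E$, and $\delta^j$ to the index $j\in\{1,\dots,10\}$. For $i\ne0$, let $(\alpha_e)_i$ be the coefficient $c_e$ of the $i$-th labelling. Then $(\alpha_e)_e=2$.

For a vertex $v$ and $X\in F$, define $\iota(v,X)\in\mathbb Z^{\mathcal I}$ as follows. Its coordinate $0$ equals $1$. Its coordinate $i\ne0$ is the form of the $i$-th labelling at $v$, evaluated at $X$. Put $\xi^w=\iota(o,w)$.

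Let $e=(h,k)$ lead from $v$ to $v'$. By Lemma 4.3, $\iota(v,X)_e=-\beta_k(X)$. Therefore
$$s_e\,\iota(v,X)=\begin{cases}\iota(v',X)&k<40,\\\iota(o,hX)&k=40.\end{cases}\tag{4.2}$$

By the same lemma there is $C\ge2$ such that, for all large $K$,
$$K/C\le|(\alpha_e)_f|\le CK\qquad(e,f\in E,\ e\ne f),\tag{4.3}$$
$$\frac{|\iota(v,X)_e|}{|X|^2}\in\begin{cases}[1/C,\ C]&\text{if $v$ is an endpoint of }e,\\ [K/C,\ CK]&\text{otherwise.}\end{cases}\tag{4.4}$$
Fix such a $K>8C^4$.

The map $\iota$ is injective. Indeed, let $\xi=\iota(v,X)$. By (4.4), the edges at $v$ are exactly those with $|\xi_e|\le C^2\min_{f\in E}|\xi_f|$, so $\xi$ determines $v$. By (4.2) it then determines $\iota(o,X)$, and hence all the $\beta_j(X)$. These determine $X$ up to sign, and $-I\notin F$.

**Step 2: all other moves lead into trees.** Define
$$D_e=\Big\{\xi:\ \xi_e\ne0,\quad\tfrac K{2C}|\xi_e|\le|\xi_f|\le2CK|\xi_e|\ \text{ for all }f\in E\setminus\{e\}\Big\}.$$
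These sets are pairwise disjoint. They miss the range of $\iota$ by (4.4), because every vertex lies on at least two edges. By (4.3),
$$0<\max_{f\in E}|\xi_f|\le4C^2|\xi_e|\quad\Longrightarrow\quad s_e\xi\in D_e.\tag{4.5}$$
The hypothesis of (4.5) holds if $\xi=\iota(v,X)$ and $v$ is not an endpoint of $e$. It also holds if $\xi\in D_f$ with $f\ne e$.

Let $\mathcal S=\{\iota(v,X):X\in\mathcal X_w,\ v\text{ a vertex}\}$. By (4.2), every element of $O_w\setminus\mathcal S$ has the form
$$s_{e_l}\cdots s_{e_1}\iota(v,X),\qquad l\ge1,$$
where $X\in\mathcal X_w$, $v$ is not an endpoint of $e_1$, and $e_{j+1}\ne e_j$. By (4.5), such a vector lies in $D_{e_l}$. It therefore determines $e_l$ and, inductively, the whole representation.

Thus the orbit graph consists of $\mathcal S$, with the edges (4.2), together with trees attached at single vertices. A solution of (4.1) on the edges (4.2) extends along these trees.

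**Step 3: conclusion.** Since $\beta_1$ is odd on $F$, the edge (4.2) has sign $-1$ exactly when $e=e_*$.

If $w=1$ in $G$, then $\iota(o,I)\in O_w$ by Lemma 4.2. Going once around the cycle of $h_0$ returns to this vector with total sign $-1$. So $O_w$ is not balanced.

If $w\ne1$, put $\epsilon(\iota(o,X))=\epsilon_0(X)$. For $v\ne o$ on the cycle of $h$, put $\epsilon(\iota(v,X))=\epsilon_0(hX)$. This is well defined by injectivity, and it solves (4.1) on the edges (4.2). By Step 2, $O_w$ is balanced. ∎

## 5. A Medium in a Cube

From now on, **all energies and eigenvalues are divided by $\pi^2$.** Put $N=2r+1$.

**Proposition 5.1.** *Let $B=(-1,1)^b$ with $b\ge2N$. From $w$ one can compute a medium on $B$ with the following properties.*

1. *Its Neumann eigenvalues below $6$, with multiplicity, are*
$$0,\quad\mu_+,\quad\mu_+,\quad\mu_-+4,\quad\mu_-+4,\qquad\text{where }\tfrac32\le\mu_\pm\le\tfrac85.$$
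2. *Its Dirichlet eigenvalues are at least $6$.*
3. *We have $\mu_+\le\mu_-$, with equality if and only if $w\ne1$ in $G$.*

It suffices to treat $b=2N$. Further variables are added by taking products with the medium $(24,1)$ on $(-1,1)$, whose first nonzero Neumann eigenvalue is $6$.

### 5.1. Slit coordinates

View $\overline B$ as a product of $N$ squares, indexed by $(\{+,-\}\times\mathcal I)\sqcup\{\diamond\}$. Accordingly write $n=(n^+,n^-,n_\diamond)$ for $n\in\mathbb Z^N$.

Call $i=(\pm,e)$, $e\in E$, a *mirror index*. For such $i$, let $\alpha_i\in\mathbb Z^N$ be $\alpha_e$ placed in the corresponding block, and put $s_in=n-n_i\alpha_i$. Put $\tau_i=\frac12$ if $i=(-,e_*)$, and $\tau_i=0$ otherwise.

Let $\gamma:\mathbb T\to\partial[-1,1]^2$ be the anticlockwise parametrization with constant speed and $\gamma(0)=(1,0)$. Define
$$\operatorname{Rot}_\psi\big(R\gamma(\theta)\big)=R\gamma(\theta+\psi).$$
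These maps are uniformly bi-Lipschitz on the square and Lipschitz in $\psi$. Also $\operatorname{Rot}_{1/2}=-1$.

Next we fold a cylinder onto the square. On the boundary of $[0,1]\times[0,\frac14]$ put
$$\Psi(1,\theta)=\gamma(\theta),\quad\Psi(R,0)=\big(\tfrac{1+R}2,0\big),\quad\Psi(0,\theta)=\big(\tfrac12-2\theta,0\big),\quad\Psi(R,\tfrac14)=(0,R).$$
Coning from the centres extends this to a piecewise affine homeomorphism onto $[0,1]^2$. Extend it to $[0,1]\times\mathbb T$ by
$$\Psi(R,-\theta)=\overline{\Psi(R,\theta)},\qquad\Psi(R,\theta+\tfrac12)=-\Psi(R,\theta),$$
where the bar denotes reflection in the first axis. Then $\Psi$ maps onto $[-1,1]^2$. Its only identifications are $(0,\theta)\sim(0,-\theta)$, which fold the inner circle onto a slit.

For $R\in[0,1]^N$ and a mirror index $i$, let
$$\ell_i(R)=\Big(\tfrac18-\max_{k\ne i}|R_k-\tfrac12|\Big)_+,\qquad P_i=\{R:R_i=0,\ \ell_i(R)>0\}.$$
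For other indices let $\ell_i=0$. In the zone $Z_i=\{R_i<\ell_i\}$ we have $R_i<\frac18$ and $R_k>\frac38$ for $k\ne i$. So the zones are disjoint.

Define $\Phi:[0,1]^N\times\mathbb T^N\to\overline B$ by
$$\Phi_i(R,\theta)=\begin{cases}R_i\gamma(\theta_i)&R\notin Z_i,\\\ell_i\operatorname{Rot}_{\psi_i}\Psi(R_i/\ell_i,\ \theta_i-\psi_i)&R\in Z_i,\end{cases}\qquad2\psi_i=\tau_i-\sum_{k\ne i}(\alpha_i)_k\theta_k.$$
The angle $\psi_i$ is defined modulo $\frac12$, and this ambiguity does not affect $\Phi_i$. The map $\Phi$ is continuous and onto. With $\theta\in[0,1)^N$, both $\Phi$ and its almost everywhere defined inverse are piecewise rational.

Over $P_i$, the map $\Phi$ identifies $\theta$ with $S_i\theta$, where $S_i$ changes only the $i$-th angle:
$$(S_i\theta)_i=2\psi_i-\theta_i=\theta_i-\alpha_i\cdot\theta+\tau_i.$$
Put $Y=(0,1)^N$, $m_k=\max\{R_k,\ell_k\}$ and $m=\prod_km_k$. The symbol $\asymp$ denotes comparability up to positive constants.

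**Lemma 5.2.** *For $v=u\circ\Phi$,*
$$\int_B|u|^2\asymp\int|v|^2m\,dR\,d\theta,\qquad\int_B|\nabla u|^2\asymp\int\Big(|\nabla_Rv|^2+\sum_km_k^{-2}|\partial_{\theta_k}v|^2\Big)m\,dR\,d\theta.$$
*Moreover, $u\in H^1(B)$ if and only if $v\in H^1_{\rm loc}(Y\times\mathbb T^N)$, both right-hand sides are finite, and the traces satisfy $v(R,\theta)=v(R,S_i\theta)$ over every $P_i$.*

*Proof.* Write $D\Phi$ in the frame $\partial_{R_k},\ m_k^{-1}\partial_{\theta_k}$. Outside the zones it is block diagonal, with blocks $(\gamma,\gamma')$ of determinant 8.

In $Z_i$ only the $i$-th block row changes. Its diagonal block is $D\operatorname{Rot}_{\psi_i}D\Psi$, which is bounded with bounded inverse. Its other blocks are bounded, because $R_i/\ell_i\le1$, $|\nabla\ell_i|\le1$ and $m_k\ge\frac38$ for $k\ne i$. Thus the matrix is block triangular, and it and its inverse are uniformly bounded. This gives the comparisons.

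Let $\Sigma\subset B$ be the image of the sets $\{R_k=\ell_k=0\}$ and of the fixed points of $S_i$ over $P_i$. It is relatively closed and semialgebraic, of codimension at least two. Such a set is removable for $H^1$, since almost every line parallel to a coordinate axis misses it.

Near a point of $B\setminus\Sigma$, the map $\Phi$ is either a bi-Lipschitz chart, or it glues two bi-Lipschitz half-charts along $R_i=0$ by $S_i$. In the second case a function that is $H^1$ on each half is $H^1$ exactly when its two traces agree. ∎

Write $v=\sum_nv_n(R)e^{2\pi\mathrm in\cdot\theta}$. Since $n\cdot S_i\theta=s_in\cdot\theta+\tau_in_i$, the trace conditions become
$$v_{s_in}=e^{2\pi\mathrm i\tau_in_i}\,v_n\quad\text{on }P_i.\tag{5.1}$$

### 5.2. The coefficients

Let $Y_0=(\frac12,1)^N$. For $0<\eta\le1$, let $\omega=1$ on $Y_0$ and $\omega=\eta$ elsewhere. There is $C_P$, independent of $\eta$, such that
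$$\int_Y|f|^2\omega m\le C_P\int_Y|\nabla f|^2\omega m\tag{5.2}$$
for every $f$ of finite norm and energy that either has $\int_{Y_0}f=0$ or vanishes on the faces $\{R_k=1\}$ of $Y_0$.

Indeed, with weight $1_{Y_0}m$ this is the Poincaré or Friedrichs inequality on $Y_0$. With weight $m$ it is the same inequality on $B$, applied through Lemma 5.2 to a function independent of $\theta$. Now use $\omega=\eta+(1-\eta)1_{Y_0}$.

Fix an integer $L\ge6\pi^2C_P$. The word $w$ enters through
$$\eta=\frac1{160\,(|\xi^w|^2+4^NL)},\qquad U_0(\xi)=\tfrac32\xi_0^2+6|\xi-\xi_0\xi^w|^2,$$
$$U(n)=U_0(n^+)+U_0(n^-)+4(n^-_0)^2+6n_\diamond^2.$$
Extend $U$ to a Hermitian form, and define
$$\|v\|^2=\int|v|^2\omega m,\qquad\mathcal E[v]=\frac1{\pi^2}\int\Big(L|\nabla_Rv|^2+\frac14U(\nabla_\theta v)+\frac\eta4\sum_km_k^{-2}|\partial_{\theta_k}v|^2\Big)\omega m.$$

By Lemma 5.2 and $m_k\le1$, the norm $\|\cdot\|$ and the form $\pi^2\mathcal E$ define a medium on $B$. Its description is computable from $w$. In Fourier modes,
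$$\mathcal E[v]=\sum_n\int_Y\Big(\frac L{\pi^2}|\nabla v_n|^2+\Big(U(n)+\eta\sum_k\frac{n_k^2}{m_k^2}\Big)|v_n|^2\Big)\omega m\,dR.\tag{5.3}$$

By (5.1) and (5.3), the Neumann operator is an orthogonal sum over the orbits in $\mathbb Z^N$ of the group generated by the $s_i$. Two of these orbits are
$$O^+=O_w\times\{0\}\times\{0\},\qquad O^-=\{0\}\times O_w\times\{0\}.$$
Denote their lowest eigenvalues by $\mu_+$ and $\mu_-+4$, respectively. These exist because $H^1(B)$ embeds compactly in $L^2(B)$.

### 5.3. Proof of Proposition 5.1

The proposition follows from the next two lemmas and Proposition 4.1.

**Lemma 5.3.** *Parts (1) and (2) of Proposition 5.1 hold.*

*Proof.* The only $n\in\mathbb Z^N$ with $U(n)<6$ are
$$0,\qquad(\pm\xi^w,0,0),\qquad(0,\pm\xi^w,0),$$
where $U$ equals $0$, $\frac32$ and $\frac{11}2$, respectively. They lie in the five orbits $\{0\},\pm O^+,\pm O^-$. These orbits are distinct, because the reflections preserve $(n^+_0,n^-_0)$.

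By (5.3), no other orbit carries an eigenvalue below 6. In each of the five orbits, impose $\int_{Y_0}v_n=0$ on its one exceptional mode. Then (5.2) gives $\mathcal E[v]\ge6\|v\|^2$. So each of them carries at most one eigenvalue below 6. The orbit $\{0\}$ carries the constants, and opposite orbits have the same eigenvalues by complex conjugation.

Since $U_0\ge\frac32$ on $O_w$, we have $\mu_\pm\ge\frac32$. For the upper bounds, place
$$\varphi(R)=\min\{1,\ (4\min_kR_k-1)_+\}$$
in the exceptional mode and zero in all others. This satisfies (5.1), because $\varphi$ vanishes on every $P_i$. We have $\varphi=1$ on $Y_0$, $|\nabla\varphi|\le4$, $m_k\ge\frac14$ on the support of $\varphi$, and $\int_{Y_0}m\ge4^{-N}$. Hence
$$\mu_\pm\le\tfrac32+16\eta\,(|\xi^w|^2+4^NL)=\tfrac85.$$

Finally, if $u\in H^1_0(B)$, then (5.2) applies to every $v_n$. This proves (2). ∎

**Lemma 5.4.** *We have $\mu_+\le\mu_-$, with equality if and only if $O_w$ is balanced.*

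*Proof.* Exchanging the radii of the two blocks preserves $\omega$ and $m$. It exchanges the weights $m_{(\pm,j)}$ and the patches $P_{(\pm,e)}$. Also $U(0,\xi,0)=U(\xi,0,0)+4$ for $\xi\in O_w$.

Therefore $\mu_+$ and $\mu_-$ are minima of the *same* Rayleigh quotient on real families $(f_\xi)_{\xi\in O_w}$. The constraints on $P_{(+,e)}$ are
$$f_{s_e\xi}=f_\xi\quad\text{for }\mu_+,\qquad f_{s_e\xi}=\chi_e(\xi)f_\xi\quad\text{for }\mu_-.$$
The conditions (5.1) from the other block are vacuous.

Taking absolute values shows that $\mu_+\le\mu_-$. If $O_w$ is balanced, multiplication by $\epsilon$ exchanges the two constraints, so equality holds.

Conversely, suppose $\mu_+=\mu_-$, and let $(f_\xi)$ be a minimizer for $\mu_-$. Then $(|f_\xi|)$ is a minimizer for $\mu_+$. Each $f_\xi$ and each $|f_\xi|$ is a weak solution in $Y$ of a locally uniformly elliptic equation with locally bounded coefficients. Such solutions are continuous. By Harnack's inequality, a nonnegative one is positive everywhere or identically zero [10, Chapter 8].

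Let $s_e\xi\ne\xi$. Near a point of $P_{(+,e)}$, all the $m_k$ are bounded below. Join $|f_\xi|$ to the reflection of $|f_{s_e\xi}|$ across this patch. Every test function in a small ball defines an admissible variation of this pair. So the joined function is a nonnegative weak solution of an equation of the same type in the ball.

By Harnack's inequality, either both components vanish identically, or both are positive up to and including the patch. The orbit is connected and the minimizer is nonzero, so the second alternative always holds.

Each $f_\xi$ therefore has a constant sign $\epsilon(\xi)$, and the constraint for $\mu_-$ gives (4.1) whenever $s_e\xi\neq\xi$. If $s_e\xi=\xi$, then $\xi_e=0$ and (4.1) is trivial. ∎

## 6. From Eigenvalues to Gaps

It remains to turn the difference $\mu_--\mu_+$ into a gap while closing all other gaps.

### 6.1. Lemmas

Let $\zeta$ be 2-periodic, equal to $3$ on $(-\frac12,\frac12)$ and to $1$ on $(\frac12,\frac32)$.

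**Lemma 6.1.** *The one-dimensional medium $(9\zeta,\zeta)$ has the following properties.*

1. *On $(0,1)$ its first two Neumann eigenvalues are $0$ and $9$. With a Neumann condition at $0$ and a Dirichlet condition at $1$, it has the eigenvalue $1$.*
2. *Its spectrum $S$ on $\mathbb R$ satisfies $S+S=[0,2]\cup[4,\infty)$.*

*Proof.* At energy $k^2$ put $\phi=\pi k/6$. In each layer $f''=-4\phi^2f$, and $f$ and $\zeta f'$ are continuous. Matching at $\frac12$ gives $\sin\phi\cos\phi=0$ for the Neumann problem and $\tan^2\phi=\frac13$ for the mixed problem. This proves (1).

Half the trace of the monodromy matrix is $1-\frac83\sin^22\phi$. Hence
$$S=[0,1]\cup\bigcup_{j\ge1}A_j,\qquad A_j=[(3j-1)^2,(3j+1)^2].$$
The interval $A_j$ has length $12j$, and the gap after it has length $6j+3\le12j$. So the intervals $A_j+A_j$, $A_j+A_{j+1}$ and $A_{j+1}+A_{j+1}$ overlap successively, and together they cover $[8,\infty)$. Also $[0,1]+[0,1]=[0,2]$ and $[0,1]+A_1=[4,17]$, while no sum lies in $(2,4)$. ∎

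**Lemma 6.2.** *Extend a medium on $Q=(-1,1)^D$ to $\mathbb R^D$ by successive reflections in faces. Let $H$ be the resulting 4-periodic operator, and let $\lambda^{\rm N}_j$ and $\lambda_j^{\rm D}$ be the Neumann and Dirichlet eigenvalues on $Q$. Then these eigenvalues all belong to $\sigma(H)$, and for every $j$ and every quasi-momentum $k$,*
$$\lambda_{2^Dj}(k)\le\lambda^{\rm D}_j,\qquad\lambda_{2^Dj+1}(k)\ge\lambda^{\rm N}_{j+1}.$$

*Proof.* Neumann eigenfunctions extend by even reflection, and Dirichlet eigenfunctions by odd reflection, to periodic weak solutions. A period cell consists of $2^D$ copies of $Q$. The inequalities follow from min–max on imposing Dirichlet or Neumann conditions on all these copies. ∎

### 6.2. Proof of Theorem 1.2

The hypothesis says that $d\ge2N+3$. Apply Proposition 5.1 with $b=d-3$.

**Step 1: doubling the cube.** Give $B\times(0,1)$ the product of this medium and that of Lemma 6.1. We glue two copies of it along
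$$\Gamma=(\partial B\times[0,1])\cup(\overline B\times\{0\}).$$

To identify the result with a cube, take the piecewise affine homeomorphism of $\partial[0,1]^2$ that fixes the left edge and sends
$$(1,0)\mapsto(\tfrac12,0),\qquad(1,1)\mapsto(1,0),\qquad(\tfrac12,1)\mapsto(1,1).$$
Cone it from the centre to obtain a bi-Lipschitz map $(s,t)\mapsto(s',t')$ of the square. Since the left edge is preserved, $s'\asymp s$. Hence
$$(z,t)\mapsto(s'z/s,\ t'),\qquad s=|z|_\infty,$$
is a bi-Lipschitz map of $\overline B\times[0,1]$ onto itself, piecewise rational together with its inverse. It takes $\Gamma$ onto the bottom face.

Transport the medium by this map and reflect it in the bottom face. This gives a medium on $Q=(-1,1)^{d-2}$. Even and odd functions on $Q$ correspond to Neumann and Dirichlet conditions on $\Gamma$. A condition on $\partial Q$ becomes the same condition at $t=1$.

Odd eigenfunctions have eigenvalue at least 6, by Proposition 5.1(2). For even ones the variables separate. By Lemma 6.1(1):

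- the Neumann eigenvalues on $Q$ below 6 are $0,\mu_+,\mu_+,\mu_-+4,\mu_-+4$;
- the Dirichlet eigenvalues on $Q$ include $1,\mu_++1,\mu_++1$.

Let $H_2$ be the periodic operator on $\mathbb R^{d-2}$ given by Lemma 6.2. Taking $j=3$ there yields
$$\{0,\ \mu_++1,\ \mu_-+4\}\subset\sigma(H_2)\subset[0,\mu_++1]\cup[\mu_-+4,\infty).\tag{6.1}$$

**Step 2: closing the other gaps.** Let $H_1$ be the operator on $\mathbb R^2$ given by the product of two copies of $(\frac{27}2\zeta,\zeta)$. By Lemma 6.1(2),
$$\sigma(H_1)=[0,3]\cup[6,\infty).$$
Put $H=H_1\otimes1+1\otimes H_2$. Since $\frac32\le\mu_\pm\le\frac85$, adding $\sigma(H_1)$ to either of the outer sets in (6.1) gives the same result:
$$\sigma(H)=\sigma(H_1)+\{0,\ \mu_++1,\ \mu_-+4\}=[0,\mu_++4]\cup[\mu_-+4,\infty).\tag{6.2}$$

By Proposition 5.1(3), this is $[0,\infty)$ if $w\ne1$. If $w=1$ it has exactly one gap, which lies in $(5,6)$.

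**Step 3: passing to a metric.** A medium defines the Laplace–Beltrami operator of the metric $\rho a^{-1}$ if $\rho^2\det(a/\rho)$ is constant. This condition is invariant under changes of variables.

In each cell use the product coordinates of the construction, with $(R,\theta)$ on $(-1,1)^{2N}$. There $a/\rho$ has a $1\times1$ block
$$c=\tfrac14(6+\eta R_\diamond^{-2}),$$
belonging to $\theta_\diamond$. The complementary block has determinant $\mathcal D\asymp\prod_{k\ne\diamond}m_k^{-2}$, and $\rho\asymp m$. Replace $c$ by
$$c'=C'/(\rho^2\mathcal D)\asymp R_\diamond^{-2}.$$
Here $C'$ is an integer so large that $c'\ge c$, and Tarski's theorem finds one. The new operator $H'$ is a Laplace–Beltrami operator with piecewise rational, uniformly elliptic coefficients. We claim that $\sigma(H')=\sigma(H)$.

The eigenfunctions on $Q$ listed in Step 1 come from the orbits $\{0\}$ and $\pm O^\pm$, so they do not depend on $\theta_\diamond$. The products of their periodic extensions with Bloch waves of $H_1$ are therefore Bloch waves of $H'$, with the same energies as for $H$. By (6.2), $\sigma(H)\subset\sigma(H')$.

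For the converse, fix a quasi-momentum $k$ for the period 4. Let $j$ be the number of eigenvalues in $[0,3]$ of the corresponding fibre of $H_1$, and put $J=3\cdot2^{d-2}j$.

Multiply these $j$ eigenfunctions by the three listed Dirichlet eigenfunctions on each copy of $Q$. The products span a $J$-dimensional space on which the forms of $H$ and $H'$ agree. Hence $\lambda_J(H'(k))\le\mu_++4$.

By Lemma 6.2, $H(k)$ has at most $J$ eigenvalues below $\mu_-+4$. Since $H'(k)\ge H(k)$, we get $\lambda_{J+1}(H'(k))\ge\mu_-+4$. This proves the claim.

Finally, transport $H'$ by $x\mapsto x/4$ to obtain a $\mathbb Z^d$-periodic operator $H_w$. Every step is computable from $w$. Restoring the factor $\pi^2$ completes the proof. ∎

### 6.3. Proof of Theorem 1.3

Borisov [5] constructed a group with 5 generators and 12 relators whose word problem is unsolvable. Theorem 1.2 applies to it for $d\ge160\cdot18+49=2929$. This proves (1).

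Suppose that a function $f$ as in (2) exists, and let $n$ be the length of the description of $H_w$. Use Theorem 1.1 to compute the bands of $H_w$ to accuracy $1/(10f(n))$, until one is certified to lie above $6\pi^2$. This reveals whether $H_w$ has a gap, and so solves the word problem, a contradiction.

For (3), the words equal to 1 are recursively enumerable, and each such equality is provable in ZFC. Theorem 1.2 is also provable in ZFC. By consistency, ZFC can therefore prove $\sigma(H_w)=[0,\infty)$ only when $w\ne1$. If it did so for every such $w$, a search through proofs would enumerate the words different from 1. The word problem would again be solvable. ∎
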